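\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ep}{\epsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nul}{Null}

\begin{document}

\title{Energy identity and Morse index stability for fractional harmonic maps in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study bounded energy sequences of smooth critical points of nonlocal $H^{n/2}$-energies, for maps from a closed $n$-manifold into an arbitrary closed manifold. In every dimension we prove the energy identity, the absence of necks, and the convergence of the spectrum of the second variation to that of the bubble tree. In particular, index plus nullity is upper semicontinuous for half-harmonic maps and for free boundary harmonic maps into Euclidean space, as predicted by Da Lio, Gianocca and Rivi\`ere.
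\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge1$, not necessarily connected, and let $N\subset\R^\ell$ be a smooth closed submanifold of positive dimension. Denote by $\Pi(c)$ the orthogonal projection onto $T_cN$ and by $A$ the second fundamental form of $N$. Fix a real, symmetric, classical pseudodifferential operator $P$ of order $n$ on $M$, with principal symbol $|\xi|_g^n$ and with $P1=0$. Set
$$E(V,V')=\int_MPV\cdot V'\,dv,\qquad E(V)=E(V,V),\qquad V,V'\in H^{n/2}(M,\R^\ell).$$
The main examples are $(-\Delta_g)^{n/2}$ and, for $n=1$, the Dirichlet-to-Neumann operator of a compact surface with boundary $M$. Our concern is the nonlocal case, in particular odd $n$, but parity plays no role in the proofs.

\begin{definition}
A map $u\in C^\infty(M,N)$ is $P$-harmonic if it is a critical point of $E$ among maps into $N$, that is,
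\begin{equation}\label{EL}
\Pi(u)Pu=0 .
\end{equation}
Its index $\Ind(u)$ and nullity $\Nul(u)$ are those of the second variation
$$Q_u(V)=E(V)+\int_MPu\cdot A_u(V,V)\,dv,\qquad V\in H^{n/2}(M,\R^\ell),\quad V\in T_uN\ \text{a.e.}$$
\end{definition}

The model on $\R^n$ is $P_0=(-\Delta)^{n/2}$, whose energy is conformally invariant. We identify $\R^n\cup\{\infty\}$ with $\Sp^n$ by stereographic projection. Then
$$P_0=J\,P_{\Sp},\qquad J(y)=\Big(\frac2{1+|y|^2}\Big)^n,$$
where $P_\Sp$ multiplies spherical harmonics of degree $j$ by $j(j+1)\cdots(j+n-1)$ (see \cite{Be}). This operator belongs to the class above, and we write $E_\Sp$ for its energy. A \emph{bubble} is a nonconstant $P_\Sp$-harmonic map $\Sp^n\to N$.

Since the work of Sacks--Uhlenbeck \cite{SU}, bubbles have been known to obstruct compactness. For harmonic maps from surfaces, neither energy nor oscillation is lost in the necks between bubbles; see for instance Parker \cite{Pa} and Qing--Tian \cite{QT}. For biharmonic maps we refer to Laurain--Rivi\`ere \cite{LaR} and Liu--Yin \cite{LY}, and for polyharmonic maps in even dimensions to Ai--Yin \cite{AY}. The nonlocal theory began with the half-harmonic maps of Da Lio--Rivi\`ere \cite{DR}, where $n=1$. Quantization in this dimension, or for the corresponding free boundary problem, was obtained by Da Lio \cite{D2}, Laurain--Petrides \cite{LP}, Da Lio--Laurain--Rivi\`ere \cite{DLR} and Jost--Liu--Zhu \cite{JLZ}. For odd $n\ge3$, Schikorra \cite{Sc} and Da Lio \cite{D1} proved H\"older regularity of weak solutions, but to our knowledge no energy identity was known, even for spherical targets.

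Our first theorem supplies it. After a constant rescaling of $g$ and $P$, which leaves $E$ unchanged, we assume that the injectivity radius exceeds $10$. Let $d$ be the distance truncated at $10$. A \emph{ball} is a pair $p=(z,r)$ with $z\in M$ and $0<r\le1$. For balls $p=(z,r)$ and $q=(x,s)$ put
$$\bar V_p=\fint_{B_r(z)}V,\qquad \osc(V;p)=\fint_{B_r(z)}|V-\bar V_p|,\qquad D(p,q)=\frac{r+s+d(x,z)}{\sqrt{rs}} .$$
Using an orthonormal frame at $z$, let $e_p(y)=\exp_z(ry)$ for $|y|<10/r$. Fix $\zeta\in C_c^\infty(B_6)$ with $\zeta=1$ on $B_5$.

\begin{theorem}\label{thmA}
Let $u_m:M\to N$ be $P$-harmonic maps with $\sup_mE(u_m)<\infty$. After passing to a subsequence, there exist a $P$-harmonic map $u$, bubbles $\omega_1,\dots,\omega_L$ $(L\ge0)$, finite sets $S_0\subset M$ and $S_i\subset\R^n$, and balls $p^i_m=(x^i_m,\lambda^i_m)$, with $\lambda_m^i\to0$ and $D(p^i_m,p^j_m)\to\infty$ for $i\ne j$, such that the following hold with $e^i_m=e_{p^i_m}$.

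\smallskip\noindent
(i) $u_m\to u$ in $C^\infty_\loc(M\setminus S_0)$, and $u_m\circ e^i_m\to\omega_i$ in $C^\infty_\loc(\R^n\setminus S_i)$.

\smallskip\noindent
(ii) There is a constant $C$ such that, for all $m$ and all balls $(x,r)$,
\begin{equation}\label{main}
\osc(u_m;(x,r))\le C\Big(\sqrt r+\sum_{i=1}^L\frac{\sqrt{r\lambda^i_m}}{r+\lambda^i_m+d(x,x^i_m)}\Big).
\end{equation}
(iii) $\displaystyle\lim_{m\to\infty}E(u_m)=E(u)+\sum_{i=1}^LE_\Sp(\omega_i)$.

\smallskip\noindent
(iv) Define $\omega_{i,m}$ by $\omega_{i,m}(e^i_m(y))=\zeta(\lambda^i_my)(\omega_i(y)-\omega_i(\infty))$, extended by zero. Then
$$u_m-u-\sum_{i=1}^L\omega_{i,m}\longrightarrow0\qquad\text{in }C^0(M)\cap H^{n/2}(M).$$
\end{theorem}

A finer question is whether the bubble tree also accounts for the Morse index. Upper semicontinuity of $\Ind+\Nul$ was proved for harmonic maps from surfaces by Yin \cite{Y1,Y2}, and for two-dimensional conformally invariant Lagrangians by Da Lio--Gianocca--Rivi\`ere \cite{DGR} and Hirsch--Lamm \cite{HL}. Michelat \cite{Mi} proved it for biharmonic maps and suggested a polyharmonic extension. All these energies are local. In \cite[\S1.1]{DGR} the same property is predicted for half-harmonic maps and free boundary surfaces. We prove it for every $P$, as a consequence of the convergence of all eigenvalues.

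\begin{theorem}\label{thmB}
In the situation of Theorem \ref{thmA}, let
$$\mu_m=dv+\sum_{i=1}^L(e^i_m)_*\big(\mathbf 1_{\{|y|<1/\lambda^i_m\}}J\,dy\big).$$
Let $\sigma^m_1\le\sigma^m_2\le\cdots$ be the eigenvalues of $Q_{u_m}$ relative to $L^2(\mu_m)$. Let $\sigma_1\le\sigma_2\le\cdots$ be the combined list, with multiplicity, of the eigenvalues of $Q_u$ relative to $L^2(M)$ and of the $Q_{\omega_i}$ relative to $L^2(\Sp^n)$. Then $\sigma^m_j\to\sigma_j$ for every $j$. In particular, for all large $m$,
\begin{align}
\Ind(u_m)&\ge\Ind(u)+\sum_{i=1}^L\Ind(\omega_i),\label{lsc}\\
(\Ind+\Nul)(u_m)&\le(\Ind+\Nul)(u)+\sum_{i=1}^L(\Ind+\Nul)(\omega_i).\label{usc}
\end{align}
\end{theorem}

Both theorems rest on (\ref{main}). Since $P$ couples all parts of the bubble tree, we estimate all necks at once. If (\ref{main}) fails, we rescale at a ball where it fails by nearly the largest factor and divide by the oscillation there. The limit is a nonconstant combination of logarithms, which a commutator form of the Pohozaev identity excludes.

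Several ingredients have precedents. Weighted blow-up arguments are familiar from the pointwise theory of critical scalar equations \cite{DHR}. Pohozaev identities are used in neck analysis in \cite{SU,LY,AY}, and a nonlocal one for $n=1$ in \cite{DLR}. To exploit (\ref{main}) we pair summability over scales with smallness at each scale. This is a discrete form of the $L^{2,1}$--$L^{2,\infty}$ duality used by Lin--Rivi\`ere \cite{LiR} and, in fourth order, by Wang--Zheng \cite{WZ}. The idea of diagonalizing the second variation with respect to an $m$-dependent inner product is taken from \cite{DGR,HL}.

For an application, let $\Sigma$ be a compact connected Riemannian surface with nonempty boundary. A \emph{free boundary harmonic map} is a smooth harmonic $U:\Sigma\to\R^\ell$ with $U(\partial\Sigma)\subset N$ and $\partial_\nu U\perp T_UN$ on $\partial\Sigma$. The conformal ones are the branched free boundary minimal surfaces (see Da Lio--Pigati \cite{DP}). The index and nullity of $U$ are those of
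\begin{equation}\label{fb}
\int_\Sigma|\nabla Y|^2+\int_{\partial\Sigma}\partial_\nu U\cdot A_U(Y,Y),\qquad Y\in H^1(\Sigma,\R^\ell),\quad Y|_{\partial\Sigma}\in T_UN .
\end{equation}

\begin{theorem}\label{thmC}
Let $U_m:\Sigma\to\R^\ell$ be free boundary harmonic maps with bounded Dirichlet energy. Along a subsequence, their traces converge as in Theorem \ref{thmA} to the traces of a free boundary harmonic map $U$ on $\Sigma$ and of nonconstant free boundary harmonic discs $\Omega_1,\dots,\Omega_L$. For large $m$, (\ref{lsc}) and (\ref{usc}) hold with $U_m,U,\Omega_i$ in place of $u_m,u,\omega_i$.
\end{theorem}

In \S2 we prove the a priori estimates and the Pohozaev lemma. In \S3 we extract the bubbles. The estimate (\ref{main}) and its consequences for the neck region are established in \S4, and the three theorems are proved in \S5.

\section{A priori estimates of $P$-harmonic maps}

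We begin with standard facts on $H^{n/2}$. G\aa rding's inequality reads
\begin{equation}\label{garding}
E(V)\ge c\|V\|^2_{H^{n/2}(M)}-C\|V\|^2_{L^2(M)} .
\end{equation}
Points have zero capacity: smooth functions vanishing near a given finite set are dense in $H^{n/2}$, and so an element of $H^{-n/2}$ with finite support is zero. Dilation invariance of $E_\Sp$ and the Poincar\'e inequality on $\Sp^n$ give, for every ball $p=(z,r)$,
\begin{equation}\label{scale}
\big\|\zeta(r\,\cdot)\,V\circ e_p-\bar V_p\big\|_{H^{n/2}(\Sp^n)}\le C\|V\|_{H^{n/2}(M)} .
\end{equation}
In the other direction, $\|\varphi\circ e_p^{-1}\|_{H^{n/2}(M)}\le C\|\varphi\|_{H^{n/2}(\R^n)}$ if $\supp\varphi\subset B_{8/r}$. Here and below such functions are extended by zero.

By \emph{chaining} we mean comparing averages over successive nested balls of comparable radii. From (\ref{scale}), the Sobolev inequality and chaining we get, when $\|V\|_{H^{n/2}(M)}\le1$,
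\begin{equation}\label{bmo}
\fint_{B_r(z)}|V-\bar V_p|^4\le C,\qquad|\bar V_p|\le C\log\frac2r,\qquad|\bar V_p-\bar V_q|\le C\log D(p,q).
\end{equation}

Next we rescale $P$. Write $e_p^*dv=r^n\theta_p\,dy$, and define
$$P^pV=r^n\theta_p\,(PV)\circ e_p,\qquad T_p\varphi=P^p(\varphi\circ e_p^{-1}),\qquad\tau_p(V)=r^n\int_M\frac{|V|\,dv}{(r+d(\cdot,z))^{2n}} .$$
Thus $E(V,\varphi\circ e_p^{-1})=\int P^pV\cdot\varphi\,dy$, and $T_p$ is symmetric for Lebesgue measure. Given balls $p_m=(z_m,r_m)$ with $r_m\to0$, we say that $V_m\to V$ \emph{along} $p_m$ if $V_m\circ e_{p_m}\to V$ in $L^1_\loc(\R^n)$ and
\begin{equation}\label{tight}
\lim_{R\to\infty}\limsup_{m\to\infty}\tau_{p_m}\big(\mathbf 1_{M\setminus B_{Rr_m}(z_m)}V_m\big)=0 .
\end{equation}
In that case $V\in L^1((1+|y|)^{-2n}dy)$, so the distribution $P_0V$ is defined. If $u:M\to N$ satisfies $\osc(u;(z,s))\le a\sqrt{s/r}$ for $r\le s\le1$, chaining gives $\fint_{B_s(z)}|u-\bar u_p|\le Ca\sqrt{s/r}$. Summing over dyadic annuli, and using that $u$ is bounded outside $B_1(z)$, we get for $R\ge1$
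\begin{equation}\label{tail}
\tau_p(u-\bar u_p)\le C(a+r^n),\qquad\tau_p\big(\mathbf 1_{M\setminus B_{Rr}(z)}(u-\bar u_p)\big)\le C(aR^{\frac12-n}+r^n).
\end{equation}
Let $\Psi^k$ denote the operators on $\R^n$ with symbols in $S^k_{1,0}$, with the usual seminorms.

\begin{lemma}\label{resc}
Let $p=(z,r)$ and $rR\le8$. The following estimates are uniform in $p$.

\noindent(a) For $\eta\in C_c^\infty(B_R)$, the operator $\eta T_p\eta$ is bounded in $\Psi^n$ and uniformly elliptic where $\eta=1$, and $\eta(T_p-P_0)\eta=O(r)$ in $\Psi^n$.

\noindent(b) If $O\subset B_R$ is open, $K\subset O$ is compact and $V=0$ on $e_p(O)$, then $\|P^pV\|_{C^j(K)}\le C\tau_p(V)$ for each $j$.

\noindent(c) If $V_m\to V$ along $p_m$, then $P^{p_m}V_m\to P_0V$ in distributions.
\end{lemma}

\begin{proof}
In normal coordinates on $B_9(z)$, the operator $\sqrt{\det g}\,P$ has full symbol $\sqrt{\det g(x)}\,|\xi|^n_{g(x)}+b(x,\xi)$. Here $b$ satisfies the $S^{n-1}_{1,0}$ estimates for $|\xi|\ge1$, and is bounded with all its $x$-derivatives for $|\xi|\le1$. The bounds are uniform in $z$ and the frame, by compactness. The symbol of $T_p$ is
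$$\theta_p(y)|\xi|^n_{g(ry)}+r^nb(ry,\xi/r).$$
For $|y|\le R$ and $|\xi|\ge1$, the first term is $|\xi|^n+O(r)$ in $S^n_{1,0}$ and the second is $O(r)$ in $S^{n-1}_{1,0}$. For $|\xi|\le2$, the symbol of $T_p-P_0$ and all its $y$-derivatives are $O(r)$. Hence the low frequency part of $\eta(T_p-P_0)\eta$ has a compactly supported kernel which is $O(r)$ in $C^\infty$. This proves (a).

The Schwartz kernel of $P$ satisfies
\begin{equation}\label{kernel}
|\nabla^j_xk(x,x')|\le C_j\,d(x,x')^{-2n-j}\qquad(x\ne x'),
\end{equation}
which gives (b). For (c), let $\varphi\in C_c^\infty(\R^n)$ and write $\int P^{p_m}V_m\cdot\varphi=\int_MV_m\cdot P(\varphi\circ e_{p_m}^{-1})$. By (a), $T_{p_m}\varphi\to P_0\varphi$ locally uniformly. The integral outside $B_{Rr_m}(z_m)$ is small for large $R$, by (\ref{kernel}) and (\ref{tight}).
\end{proof}

The next lemma gives regularity above the critical exponent.

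\begin{lemma}\label{subcrit}
Let $T\in\Psi^n$ be scalar and elliptic on $B_2$, let $h\in C^\infty(B_2,\R^\ell)$, and let $v\in H^s(\R^n,\R^\ell)$ with $s>n/2$. Suppose that $v(B_2)\subset N$ and $\Pi(v)(Tv+h)=0$ in $B_2$. Then $v\in C^\infty(B_2)$. The interior bounds depend only on $N$, $s$, $\|v\|_{H^s}$, the ellipticity of $T$, and seminorms of $T$ and $h$.
\end{lemma}

\begin{proof}
Let $\pi\in C_c^\infty(\R^\ell,\R^\ell)$ agree near $N$ with the nearest point projection. Put $\Gamma=d\pi(v)$, so that $\Gamma-d\pi(0)\in H^s$ and $\Gamma=\Pi(v)$ in $B_2$. Fix $0<\gamma<\min\{1,s-n/2\}$, and let $\Gamma\prec f$ be Bony's paraproduct. We use the paralinearization, commutator and product theorems of paradifferential calculus (\cite{Bo}; see also \cite[Chapter 3]{T}). They state, with corresponding norm bounds, that
\begin{gather*}
\pi(v)-\pi(0)-\Gamma\prec v\in H^{s+\gamma},\qquad T(\Gamma\prec v)-\Gamma\prec Tv\in H^{s-n+\gamma},\\
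\Gamma f-\Gamma\prec f\in H^{s-n+\gamma}\quad\text{for }f\in H^{s-n}.
\end{gather*}
The last assertion uses $s+(s-n)>0$. Since $v=\pi(v)$ in $B_2$ and $T$ is pseudolocal, modulo $H^{s-n+\gamma}_\loc(B_2)$ we have
$$Tv\equiv T(\Gamma\prec v)\equiv\Gamma\prec Tv\equiv\Gamma\,Tv=-\Gamma h\equiv0 .$$
Ellipticity gives $v\in H^{s+\gamma}_\loc(B_2)$. Now replace $v$ by $\psi v$ and $h$ by $h+T((1-\psi)v)$, where $\psi\in C_c^\infty(B_2)$ equals $1$ on a slightly smaller ball, and iterate.
\end{proof}

\begin{theorem}\label{epsreg}
There is $\ep_0>0$ with the following property. Let $u$ be $P$-harmonic, let $p=(z,r)$, and suppose that $\osc(u;(x,s))\le\ep_0$ whenever $d(x,z)\le4r$ and $s\le r$. Then, for all $j$ and all $c\in\R^\ell$,
\begin{equation}\label{linear}
\|u\circ e_p-c\|_{C^j(B_1)}+\|P^pu\|_{C^j(B_1)}\le C_j\,\tau_p(u-c).
\end{equation}
\end{theorem}

\begin{proof}
Choose $\eta\in C_c^\infty(B_3)$ equal to $1$ on $B_{5/2}$, and $\tilde\eta\in C_c^\infty(B_4)$ equal to $1$ on $B_3$. For a ball $q$ and $c\in\R^\ell$, the condition $P1=0$ gives $P^qu=Tv+h$ in $B_2$, where
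\begin{equation}\label{split}
T=\tilde\eta T_q\tilde\eta,\qquad v=\eta\,(u\circ e_q-c),\qquad\|v\|_{L^1}+\|h\|_{C^j(B_2)}\le C_j\tau_q(u-c).
\end{equation}
The bound on $h$ is Lemma \ref{resc}(b).

\emph{Step 1: uniform bounds.} Put $[u]=\sum_{j=1}^n|\nabla^ju|^{1/j}$. Suppose that $[u]\le6/s$ on $B_{3s}(x)$ for a ball $q=(x,s)$. Take $c=0$ in (\ref{split}). Then $v$ is bounded in $H^n$, and $\tau_q(u)\le C$. By Lemma \ref{subcrit}, $u\circ e_q$ satisfies uniform bounds in $C^\infty_\loc(B_2)$.

Let $\Theta$ be the maximum of $(4r-d(\cdot,z))[u]$ on $\overline{B_{4r}(z)}$, attained at $x$. If $\Theta\ge6$, put $s=1/[u](x)\le r$. Then $[u]\le2/s$ on $B_{3s}(x)$, so $u\circ e_{(x,s)}$ is uniformly bounded in $C^{n+1}(B_1)$. Interpolation with $\osc(u;(x,s))\le\ep_0$ gives $s[u](x)\le1/2$ when $\ep_0$ is small, a contradiction. Hence $\Theta<6$ and $[u]\le6/r$ on $B_{3r}(z)$. Therefore $u\circ e_p$ is uniformly bounded in $C^\infty_\loc(B_2)$.

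\emph{Step 2: linear bounds.} Use (\ref{split}) with $q=p$. Let $\Gamma=\psi\,\Pi(u\circ e_p)$, where $\psi\in C_c^\infty(B_2)$ equals $1$ on $B_{7/4}$, and define
$$\mathcal Lf=\Gamma\,Tf-T(1-\Delta)^{-1}\dv\big((I-\Gamma)\nabla f\big).$$
By Step 1, $\mathcal L-T$ is bounded in $\Psi^{n-1}$, so $\mathcal L$ is uniformly elliptic on $B_2$. On $B_{7/4}$ we have $\Gamma Tv=-\Gamma h$ by (\ref{EL}), and $(I-\Gamma)\nabla v=0$ because $u$ maps into $N$. Pseudolocality and (\ref{split}) give $\|\mathcal Lv\|_{C^j(B_{3/2})}\le C_j\tau_p(u-c)$ for every $j$. Interior elliptic estimates give the same bounds for $v$ on $B_{5/4}$, and then for $Tv+h$ on $B_1$.
\end{proof}

A $P$-harmonic map satisfies $Pu\cdot du=0$. We now show that this identity excludes logarithmic poles from blow-up limits.

\begin{lemma}\label{poho}
Let $V_m\in C^\infty(M,\R^\ell)$ satisfy $PV_m\cdot dV_m=0$. Let $S\subset\R^n$ be finite, and suppose that $V_m$ converges along $p_m=(z_m,r_m)$ to
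$$V=b+\sum_{y_0\in S}b_{y_0}\log|\cdot-y_0|,\qquad b,\,b_{y_0}\in\R^\ell .$$
Suppose also that $v_m:=V_m\circ e_{p_m}\to V$ in $C^\infty_\loc(\R^n\setminus S)$, and that $r_m\|\eta v_m\|^2_{H^{n/2}}\to0$ for every $\eta\in C_c^\infty(\R^n)$. Then every $b_{y_0}$ is zero.
\end{lemma}

\begin{proof}
Fix $y_0\in S$. Choose $\eta,\chi,\tilde\chi\in C_c^\infty(\R^n)$ with $\eta=1$ near $y_0$, $\chi=1$ near $\supp\eta$, $\tilde\chi=1$ near $\supp\chi$, and $S\cap\supp\tilde\chi=\{y_0\}$. Let $X=\chi\,(y-y_0)\cdot\nabla$, with adjoint $X^*=-X-\dv X$. Put
$$T_m=\tilde\chi T_{p_m}\tilde\chi,\quad v_m'=\eta v_m,\quad v_m''=(1-\eta)v_m,\quad f_m=P^{p_m}\big((1-\eta\circ e_{p_m}^{-1})V_m\big).$$
Near $\supp\chi$ we have $P^{p_m}V_m=T_mv'_m+f_m$. Therefore
\begin{equation}\label{three}
0=\int P^{p_m}V_m\cdot Xv_m=\int T_mv_m'\cdot Xv_m'+\int v_m'\cdot(T_mXv_m''+X^*f_m)+\int f_m\cdot Xv_m'' .
\end{equation}
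Since $Xv'_m=(y-y_0)\cdot\nabla v'_m$, dilation invariance gives $\int P_0v'_m\cdot Xv'_m=0$. The operator $F_m=T_m-\tilde\chi P_0\tilde\chi$ is symmetric and is $O(r_m)$ in $\Psi^n$. So the first term on the right of (\ref{three}) equals
$$\frac12\int v_m'\cdot\big([F_m,X]-(\dv X)F_m\big)v_m'=O\big(r_m\|v'_m\|^2_{H^{n/2}}\big)\longrightarrow0 .$$
Next, $v'_m\to\eta V$ in $L^1$, and $v_m''\to V'':=(1-\eta)V$ smoothly near $\supp\tilde\chi$. By Lemma \ref{resc}(a),(b), $f_m$ is bounded in $C^\infty$ near $\supp\chi$, and by (c) its limit is $P_0V''$. Thus
$$\Phi(V):=\int\eta V\cdot(P_0XV''+X^*P_0V'')+\int P_0V''\cdot XV''=0 .$$

To evaluate $\Phi(V)$, let $V^\ep=V*\phi_\ep$ be a standard mollification. Then $V^\ep\to V$ in $C^\infty_\loc(\R^n\setminus S)$ and in $L^1((1+|y|)^{-2n}dy)$, so $\Phi(V^\ep)\to\Phi(V)$. The decomposition in (\ref{three}), applied to $P_0$, shows that $\Phi(V^\ep)=\int P_0V^\ep\cdot XV^\ep$. Since $P_0\log|y|=-\gamma_n\delta_0$ with $\gamma_n>0$,
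$$\Phi(V^\ep)=-\gamma_n|b_{y_0}|^2\iint\phi_\ep(y)\phi_\ep(y')\frac{y\cdot(y-y')}{|y-y'|^2}\,dy'dy+O(\ep),$$
with a principal value if $n=1$. Symmetrizing in $y$ and $y'$ shows that the double integral is $1/2$. Hence $b_{y_0}=0$.
\end{proof}

\section{Blow up analysis and extraction of bubbles}

We call sequences of balls $p^i_m=(x^i_m,\lambda^i_m)$, $1\le i\le L$, a \emph{separated family} if $\lambda^i_m\to0$ and $D(p^i_m,p^j_m)\to\infty$ for $i\neq j$. The empty family is allowed. To such a family we attach a weight on balls and a $1$-Lipschitz radius function,
$$w_m(x,s)=\sqrt s+\sum_{i=1}^L\frac1{D((x,s),p^i_m)},\qquad\rho_m(x)=\min\Big\{1,\ \min_i\big(\lambda^i_m+d(x,x^i_m)\big)\Big\}.$$
The definition of $D$ gives $D\ge2$ and $D(p,q)\le D(p,q')D(q',q)$. Moreover $D((x,s),p^i_m)^{-1}\le\sqrt{st}/(s+t)$, where $t=\lambda^i_m+d(x,x^i_m)$. It follows that
\begin{gather}
w_m(q')\le D(q,q')\,w_m(q),\label{w1}\\
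w_m(x,s)\le(L+1)\sqrt{s/\rho_m(x)},\label{w2}\\
\sum_{j\ge0}w_m(x,2^{-j})^\beta\le C(L,\beta)\qquad(\beta>0).\label{w3}
\end{gather}

Let $q=(q_m)$ be any sequence of balls with radii $r_m\to0$. Pass to a subsequence along which each $\lambda^i_m/r_m$ converges in $[0,\infty]$, and each $x^i_m$, read in the chart $e_{q_m}$, either converges or leaves every bounded set. Let $S(q)\subset\R^n$ be the set of finite limits of $e_{q_m}^{-1}(x^i_m)$, over those $i$ for which $\lambda^i_m/r_m\to0$. By the definition of $\rho_m$,
\begin{equation}\label{rho}
\liminf_{m\to\infty}\ \inf_K\ r_m^{-1}\rho_m\circ e_{q_m}>0\qquad\text{for compact }K\subset\R^n\setminus S(q).
\end{equation}
Passing to a subsequence, let $S_0\subset M$ be the set of limits of the $x^i_m$, and let $S_i=S(p^i)$. For $R>1$ define
$$G^0_m(R)=\{\dist(\cdot,S_0)\ge1/R\},\qquad G^i_m(R)=e^i_m\big(\{|y|\le R,\ \dist(y,S_i)\ge1/R\}\big).$$
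For fixed $R$ and large $m$, $\rho_m$ is comparable to $1$ on $G^0_m(R)$ and to $\lambda^i_m$ on $G^i_m(R)$. These sets are therefore disjoint for large $m$, since a common point of $G^i_m(R)$ and $G^j_m(R)$, $i,j\ge1$, would bound $D(p^i_m,p^j_m)$. The complement of their union is the \emph{neck region} $\mathcal N_m(R)$. It satisfies
\begin{equation}\label{necksmall}
\lim_{R\to\infty}\limsup_{m\to\infty}\ \sup_{x\in\mathcal N_m(R)}w_m(x,\rho_m(x))=0 .
\end{equation}
Indeed, suppose that $w_m(x,\rho_m(x))\ge(L+1)\delta$. Then either $\rho_m(x)\ge\delta^2$, or for some $i$ we have $\rho_m(x)\ge\delta^2\lambda^i_m$ and $d(x,x^i_m)\le\delta^{-2}\lambda^i_m$. In both cases $x\notin\mathcal N_m(R)$ if $R>\delta^{-2}$ and $m$ is large.

Now put
$$\|V\|_m=\|V\|_{H^{n/2}(M)}+\sum_{i=1}^L|\bar V_{p^i_m}|,\qquad\mathcal H=H^{n/2}(M,\R^\ell)\oplus H^{n/2}(\Sp^n,\R^\ell)^{L},$$
and $E_\infty(V)=E(V^0)+\sum_iE_\Sp(V^i)$ for $V=(V^0,\dots,V^L)\in\mathcal H$. If $\|V_m\|_m$ is bounded, then by (\ref{scale}) and Rellich's theorem a subsequence has a \emph{profile} $V\in\mathcal H$. By this we mean that $V_m\to V^0$ in $L^2(M)$ and $V_m\circ e^i_m\to V^i$ in $L^2_\loc(\R^n)$.

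Let $\mathcal D\subset\mathcal H$ be the dense subspace of all $\varphi$ with $\varphi^0\in C_c^\infty(M\setminus S_0)$ and $\varphi^i\in C_c^\infty(\R^n\setminus S_i)$. For $\varphi\in\mathcal D$ set
$$\varphi_m=\varphi^0+\sum_{i=1}^L\varphi^i\circ(e^i_m)^{-1}.$$
Both $\|\varphi_m\|_m$ and $\|\varphi_m\|_{L^\infty}$ are bounded. Since the $G^i_m(R)$ are disjoint, $\varphi_m$ has profile $\varphi$.

\begin{lemma}\label{bessel}
Suppose that $\|V_m\|_m$ is bounded and $V_m$ has profile $V$. Then $E(V_m,\varphi_m)\to E_\infty(V,\varphi)$ for all $\varphi\in\mathcal D$, and
$$\liminf_{m\to\infty}E(V_m)\ge E_\infty(V).$$
\end{lemma}

\begin{proof}
By (\ref{bmo}), the average of $|V_m|$ on $B_s(x^i_m)$ is at most $C\log(2s/\lambda^i_m)$ for $\lambda^i_m\le s\le1$. Hence $V_m\to V^i$ along $p^i_m$, and Lemma \ref{resc}(c) gives the first assertion. In particular $E(\varphi_m)\to E_\infty(\varphi)$. Applying (\ref{garding}) to $V_m-\varphi_m$, we obtain
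$$\liminf_{m\to\infty} E(V_m)\ge2E_\infty(V,\varphi)-E_\infty(\varphi)-C\|V^0-\varphi^0\|^2_{L^2(M)} .$$
Now let $\varphi\to V$ in $\mathcal H$.
\end{proof}

From now on $u_m$ is as in Theorem \ref{thmA}. By (\ref{garding}) it is bounded in $H^{n/2}(M)$. We say that a separated family \emph{captures the level} $\ep$ if there is $c_0>0$ such that, for all $m$ and all balls $q$,
\begin{equation}\label{capture}
\osc(u_m;q)\ge\ep\quad\Longrightarrow\quad w_m(q)\ge c_0 .
\end{equation}

\begin{lemma}\label{extract}
Let $\ep>0$. After passing to a subsequence, every separated family with $\osc(u_m;p^i_m)\ge\ep$ for all $i,m$ can be enlarged to one which has the same property and captures the level $\ep$.
\end{lemma}

\begin{proof}
For each fixed $m$, balls with $\osc(u_m;q)\ge\ep$ have radius bounded below. So if (\ref{capture}) fails for every $c_0$, then along a subsequence there are balls $q_m$ with $\osc(u_m;q_m)\ge\ep$ and $w_m(q_m)\to0$. Adding $(q_m)$ gives a larger separated family, and we repeat.

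At each stage, a subsequence of $u_m$ has a profile $(u,\omega_1,\dots,\omega_L)$. Each $\omega_i$ has mean oscillation at least $\ep$ on $B_1$, so $E_\Sp(\omega_i)\ge c\ep^2$. Also $E(u)\ge-C$ by (\ref{garding}). Lemma \ref{bessel} gives $cL\ep^2\le C+\sup_mE(u_m)$, so the process stops.
\end{proof}

\begin{lemma}\label{regular}
Suppose that a separated family captures the level $\ep_0$. There is $\kappa\in(0,1)$ such that (\ref{linear}) holds for $u_m$ on every ball $(x,r)$ with $r\le\kappa\rho_m(x)$. Consequently, for $(q_m)$ and $K$ as in (\ref{rho}), all $c\in\R^\ell$ and all large $m$,
\begin{equation}\label{linear2}
\|u_m\circ e_{q_m}-c\|_{C^j(K)}+\|P^{q_m}u_m\|_{C^j(K)}\le C_{j,K}\,\tau_{q_m}(u_m-c).
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa\le1/8$, $s\le r$ and $d(x',x)\le4r$. Then $\rho_m(x')\ge\rho_m(x)/2$, and (\ref{w2}) gives $w_m(x',s)\le(L+1)\sqrt{2\kappa}$. For small $\kappa$ this is less than $c_0$, so Theorem \ref{epsreg} applies.

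By (\ref{rho}), there is a fixed $t>0$ such that it applies on all balls $p=(e_{q_m}(y),tr_m)$ with $y\in K$. For these balls $\tau_p\le C\tau_{q_m}$, and (\ref{linear2}) follows.
\end{proof}

\section{Oscillation estimate in the neck region}

Starting from the empty family, use Lemma \ref{extract} to fix a subsequence and a family that captures the level $\ep_0$.

\begin{lemma}\label{key}
There is $\ep_1\in(0,\ep_0)$ such that, for no $m$ and no ball $q=(z,r)$, the number $a=\osc(u_m;q)$ satisfies
\begin{equation}\label{bad}
a\le\ep_1,\qquad r\le\ep_1a^2,\qquad\osc(u_m;q')\le2a\,D(q,q')\ \text{ for all balls }q'.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that there are examples with $\ep_1\to0$. Their indices $m$ tend to infinity, because for fixed $m$ we have $a\le C_mr$. Along a subsequence we thus obtain balls $q_m=(z_m,r_m)$ satisfying the last condition in (\ref{bad}), with
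$$a_m\to0,\qquad r_m/a_m^2\to0 .$$
Let $c_m\in N$ be a point nearest to the average of $u_m$ over $q_m$. It lies within $a_m$ of that average, and we may assume that $c_m\to c$. Put
$$V_m=\frac{u_m-c_m}{a_m},\qquad v_m=V_m\circ e_{q_m},\qquad S=S(q).$$

\emph{Step 1: convergence.} We have $\osc(u_m;(z_m,s))\le4a_m\sqrt{s/r_m}$ for $r_m\le s\le1$, and $r_m^n/a_m\to0$. By (\ref{tail}), $\tau_{q_m}(V_m)$ is bounded and (\ref{tight}) holds along $q_m$. By (\ref{linear2}), after passing to a subsequence, $v_m$ and $P^{q_m}V_m$ converge in $C^\infty_\loc(\R^n\setminus S)$. Let $V$ be the limit of $v_m$.

For each fixed $y_0\in\R^n$, the last condition in (\ref{bad}) and chaining give
\begin{equation}\label{growth}
\limsup_{m\to\infty}\fint_{B_t(y_0)}|v_m|\le C(y_0)\,(t^{-1/2}+t^{1/2})\qquad(t>0).
\end{equation}
Since $t^{n-1/2}\to0$ as $t\to0$, no $L^1$ mass concentrates on $S$. Hence $V_m\to V$ along $q_m$. The function $V$ satisfies the bound in (\ref{growth}) and has mean oscillation $1$ on $B_1$. In particular it is not constant.

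\emph{Step 2: the limit equation.} As $N$ is smooth and compact, $|(I-\Pi(c_m))v_m|\le Ca_m|v_m|^2$. So $V$ takes values in $T_cN$. Away from $S$ we have $u_m\circ e_{q_m}\to c$, and $P^{q_m}V_m\to P_0V$ by Lemma \ref{resc}(c). Thus (\ref{EL}) gives $\Pi(c)P_0V=0$ there. Together these facts show that $P_0V$ is supported in $S$, so it is a finite sum of derivatives of Dirac masses.

Let $y_0\in S$, $\varphi\in C_c^\infty(\R^n)$ and $\varphi_t=\varphi((\cdot-y_0)/t)$. Then $|P_0\varphi_t|\le Ct^n(t+|y-y_0|)^{-2n}$, and (\ref{growth}) yields
$$|\langle P_0V,\varphi_t\rangle|\le Ct^{-1/2}\qquad(0<t\le1).$$
Taking $\varphi(y)=y^\alpha$ near $0$ shows that $\partial^\alpha\delta_{y_0}$ does not occur when $|\alpha|\ge1$. Hence there are vectors $b_{y_0}$ such that $Z=V-\sum_{y_0\in S}b_{y_0}\log|\cdot-y_0|$ satisfies $P_0Z=0$ on $\R^n$.

The identity $\int Z\,P_0\varphi=0$ extends to Schwartz functions $\varphi$, because $Z\in L^1((1+|y|)^{-2n}dy)$. So the Fourier transform of $Z$ is supported at the origin, and $Z$ is a polynomial. By (\ref{growth}) it is constant.

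\emph{Step 3: the poles vanish.} We have $PV_m\cdot dV_m=0$. By (\ref{scale}), $r_m\|\eta v_m\|^2_{H^{n/2}}\le C_\eta r_m/a_m^2\to0$ for every $\eta\in C_c^\infty(\R^n)$. Lemma \ref{poho} shows that all $b_{y_0}$ vanish. Thus $V$ is constant, contrary to Step 1.
\end{proof}

Apply Lemma \ref{extract} once more, to enlarge the family to one that captures the level $\ep_1$, and hence also $\ep_0$. This family and the corresponding subsequence are fixed from now on, and the notation of \S3 refers to them.

\begin{theorem}\label{decay}
There is a constant $C$ such that $\osc(u_m;q)\le Cw_m(q)$ for all $m$ and all balls $q$.
\end{theorem}

\begin{proof}
The number $\Theta_m=\sup_q\osc(u_m;q)/w_m(q)$ is finite, because $u_m$ is smooth and $w_m(x,s)\ge\sqrt s$. Suppose that $\Theta_m\to\infty$ along a subsequence. Choose $q_m=(z_m,r_m)$ with
$$a_m:=\osc(u_m;q_m)\ge\tfrac12\Theta_mw_m(q_m).$$
Since $a_m$ is bounded, $w_m(q_m)\to0$, and so $a_m<\ep_1$ for large $m$ by (\ref{capture}). Also $r_m\le4a_m^2/\Theta_m^2$. Finally, (\ref{w1}) gives
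$$\osc(u_m;q')\le\Theta_mw_m(q')\le2a_mD(q_m,q')$$
for every $q'$. This contradicts Lemma \ref{key}.
\end{proof}

Set $\hat w_m(x)=w_m(x,\rho_m(x))$ and $W_m=\rho_m^{-n}\hat w_m$.

\begin{corollary}\label{neck}
For all $m$ and $j\ge1$,
\begin{equation}\label{pointwise}
|\nabla^ju_m|\le C_j\rho_m^{-j}\hat w_m,\qquad|Pu_m|+\frac{d\mu_m}{dv}\le CW_m .
\end{equation}
Moreover $\int_MW_m\,dv\le C$, and there are numbers $\delta_m(R)$ with $\lim_{R\to\infty}\limsup_{m\to\infty}\delta_m(R)=0$ such that
\begin{equation}\label{noneck}
\int_{\mathcal N_m(R)}W_m|V|^2\,dv\le\delta_m(R)\,\|V\|_m^2\qquad\text{for all }V\in H^{n/2}(M,\R^\ell).
\end{equation}
\end{corollary}

\begin{proof}
Let $p=(x,\kappa\rho_m(x))$, and let $c$ be the average of $u_m$ over $p$. Theorem \ref{decay}, (\ref{w1}) and (\ref{tail}) give $\tau_p(u_m-c)\le C\hat w_m(x)$. The bounds on $\nabla^ju_m$ and $Pu_m$ now follow from Lemma \ref{regular}. The $i$-th summand of $\mu_m$ has density at most
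\begin{equation}\label{density}
\frac{C(\lambda^i_m)^n}{(\lambda^i_m+d(x,x^i_m))^{2n}}\le C\rho_m(x)^{-n}D\big((x,\rho_m(x)),p^i_m\big)^{-2n}.
\end{equation}
Together with $W_m\ge1$, this completes the proof of (\ref{pointwise}).

We claim that
\begin{equation}\label{L4}
\int_M\rho_m^{-n}\hat w_m^{1/2}(1+|V|^4)\,dv\le C\qquad\text{if }\|V\|_m\le1 .
\end{equation}
On $\{\rho_m>1/2\}$ this is the Sobolev inequality. If $2^{-j-1}<\rho_m(x)\le2^{-j}$ with $j\ge1$, then $x$ lies in one of the balls $q=(x^i_m,2^{-j})$, and $\hat w_m(x)\le Cw_m(q)$. Use (\ref{bmo}), comparing $q$ with the scale that gives the largest term of $w_m(q)$. This gives $|\bar V_q|\le C\log(2+1/w_m(q))$. By (\ref{bmo}) again, the points $x$ belonging to a given pair $(i,j)$ contribute at most
$$Cw_m(q)^{1/2}\log^4\big(2+1/w_m(q)\big)\le Cw_m(q)^{1/4}.$$
Summing over $i$ and $j$ with (\ref{w3}) proves (\ref{L4}).

Since $\hat w_m$ is bounded, (\ref{L4}) gives $\int W_m\le C$. It also gives (\ref{noneck}) with $\delta_m(R)=C\sup_{\mathcal N_m(R)}\hat w_m^{1/2}$, which has the required limit by (\ref{necksmall}).
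\end{proof}

\section{Proof of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}}

\begin{proof}[Proof of Theorem \ref{thmA}]
Part (ii) is Theorem \ref{decay}. Pass to a subsequence for which $u_m$ has a profile $(u,\omega_1,\dots,\omega_L)$. Each $\omega_i$ is nonconstant, since $\osc(u_m;p^i_m)\ge\ep_1$.

\emph{Part (i).} The smooth convergence follows from Lemma \ref{regular}. That lemma and Lemma \ref{resc}(c) also give
\begin{equation}\label{Pconv}
Pu_m\to Pu\ \text{ in }C^\infty_\loc(M\setminus S_0),\qquad P^{p^i_m}u_m\to JP_\Sp\omega_i\ \text{ in }C^\infty_\loc(\R^n\setminus S_i).
\end{equation}
So $u$ and $\omega_i$ solve their equations away from the finite sets $S_0\subset M$ and $S_i\cup\{\infty\}\subset\Sp^n$. It remains to remove these punctures.

Letting $m\to\infty$ in (\ref{main}) and (\ref{pointwise}) gives $\osc(u;(x,s))\le C\sqrt s$, and $|\nabla^ju|\le C_j\dist(\cdot,S_0)^{1/2-j}$ near $S_0$. In the chart $e^i_m$, only the $i$-th term of $w_m$ survives in the limit. Writing $\rho(y)=\min\{1+|y|,\dist(y,S_i)\}$, we get
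$$\osc(\omega_i;B_s(y))\le\frac{C\sqrt s}{1+s+|y|}\quad(s>0),\qquad|\nabla^j\omega_i(y)|\le\frac{C_j\,\rho(y)^{1/2-j}}{1+|y|}\quad(j\ge1).$$
Let $f$ be one of these maps, and let $t$ be the distance in $M$ or $\Sp^n$ to one of its punctures. By chaining, the averages of $f$ on balls shrinking to the puncture converge to some $c$. For the puncture $\infty$ we use the balls $B_s(0)$ with $s\to\infty$ instead. The estimates above then give, near the puncture,
$$|\nabla^j(f-c)|\le C_j\,t^{1/2-j}\qquad(j\ge0).$$
In a dyadic partition of unity, the piece of $f-c$ at distance $2^{-k}$ has $H^s$-norm $O(2^{k(s-(n+1)/2)})$. Thus $f\in H^s$ for $s=n/2+1/4$. The left side of the equation for $f$ then lies in $H^s\cdot H^{s-n}\subset H^{-n/2}$. It has finite support, so it vanishes. Lemma \ref{subcrit}, localized as in (\ref{split}), shows that $f$ is smooth.

\emph{Part (iii).} Write $E(u_m)=\int_Mu_m\cdot Pu_m\,dv$. By (i) and (\ref{Pconv}), the integral over $\bigcup_{i\ge0}G^i_m(R)$ tends to $E(u)+\sum_iE_\Sp(\omega_i)$ as $m\to\infty$ and then $R\to\infty$. The integral over $\mathcal N_m(R)$ is $O(\delta_m(R))$, by (\ref{pointwise}) and (\ref{noneck}) with $V$ constant.

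\emph{Part (iv).} Write $\lambda=\lambda^i_m$. Since $\omega_i$ is smooth on $\Sp^n$,
\begin{equation}\label{bub}
|\nabla^j\omega_{i,m}|\le C_j\,\lambda\,(\lambda+d(\cdot,x^i_m))^{-1-j}\qquad(j\ge0).
\end{equation}
We claim that
\begin{equation}\label{bub2}
\osc(\omega_{i,m};q)\le C/D(q,p^i_m),\qquad\|P\omega_{i,m}\|_{L^1(M)}\le C .
\end{equation}
Let $q=(x,s)$. If $2s\le\lambda+d(x,x^i_m)$, the first bound follows from (\ref{bub}) with $j=1$. Otherwise $D(q,p^i_m)\le3\sqrt{s/\lambda}$, and it follows by integrating $|\omega_{i,m}|\le C(\lambda/d(\cdot,x^i_m))^{1/2}$ over $B_{3s}(x^i_m)$.

For the second bound, split $\omega_{i,m}$ dyadically into pieces $\varphi\circ e_p^{-1}$, where $p=(x^i_m,2^{-k})$ and $\lambda\le2^{-k}\le1$. Each $\varphi$ is supported in $B_6$ and is $O(2^k\lambda)$ in $C^\infty$. By Lemma \ref{resc}(a) and (\ref{kernel}), $\|P(\varphi\circ e_p^{-1})\|_{L^1}\le C2^k\lambda$. Summing over $k$ proves (\ref{bub2}).

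Let $Z_m=u_m-u-\sum_i\omega_{i,m}$. We now know that
$$\osc(Z_m;q)\le Cw_m(q),\qquad\|PZ_m\|_{L^1}\le C,\qquad\|Z_m\|_{L^1}\to0 .$$
We show that $\beta_m:=\sup_q\osc(Z_m;q)\to0$. Otherwise, along a subsequence, $\osc(Z_m;q_m)$ and hence $w_m(q_m)$ are bounded below for some balls $q_m$. Their radii tend to zero because $Z_m\to0$ in $L^1$. So we may assume that $D(q_m,p^i_m)$ is bounded for some $i$. But then the oscillation on $q_m$ tends to zero for $u_m-\omega_{i,m}$ by (i), for $u$ by continuity, and for $\omega_{j,m}$ with $j\ne i$ by (\ref{bub2}). This is a contradiction.

By chaining and (\ref{w3}), for every $x\in M$,
$$|Z_m(x)|\le C\|Z_m\|_{L^1}+C\beta_m^{1/2}\sum_{j\ge0}w_m(x,2^{-j})^{1/2}\le C\|Z_m\|_{L^1}+C\beta_m^{1/2}.$$
So $Z_m\to0$ uniformly. Finally $|E(Z_m)|\le\|Z_m\|_{L^\infty}\|PZ_m\|_{L^1}\to0$, and (\ref{garding}) gives $Z_m\to0$ in $H^{n/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
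Let $\mathcal T_m$ be the domain of $Q_{u_m}$. Let $\mathcal T\subset\mathcal H$ consist of the fields tangent to $N$ along $(u,\omega_1,\dots,\omega_L)$. On $\mathcal T$ put $Q_\infty(V)=Q_u(V^0)+\sum_iQ_{\omega_i}(V^i)$, and let $\langle\cdot,\cdot\rangle_\infty$ be the sum of the $L^2$ products on $M$ and on the $L$ round spheres. Then the $\sigma_j$ are the min-max values of $Q_\infty$ relative to $\langle\cdot,\cdot\rangle_\infty$.

\emph{Step 1: coercivity.} We have $|\bar V_{p^i_m}|\le C\|V\|_{L^2(\mu_m)}$. So (\ref{garding}) gives
$$E(V)\ge c\|V\|_m^2-C\|V\|^2_{L^2(\mu_m)} .$$
Outside $\mathcal N_m(R)$ we have $W_m\,dv\le C_R\,d\mu_m$ for large $m$. By Corollary \ref{neck},
$$\int_M|Pu_m||V|^2\,dv\le C\delta_m(R)\|V\|^2_m+C_R\|V\|^2_{L^2(\mu_m)} .$$
Fixing $R$ large, we obtain for all large $m$
\begin{equation}\label{coercive}
Q_{u_m}(V)\ge c\|V\|^2_m-C\|V\|^2_{L^2(\mu_m)}\qquad(V\in\mathcal T_m).
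\end{equation}

\emph{Step 2: passage to the limit.} Suppose that $V_m,V'_m\in\mathcal T_m$ are bounded in $\|\cdot\|_m$ and have profiles $V,V'$. These profiles lie in $\mathcal T$, by Theorem \ref{thmA}(i). By (\ref{density}) and separation, the density of $\mu_m$ tends uniformly to $1$ on $G^0_m(R)$. For the same reason, in the chart $e^i_m$ it tends uniformly to $J$ on $G^i_m(R)$. Use these facts and (\ref{Pconv}) on the sets $G^i_m(R)$, and Corollary \ref{neck} on $\mathcal N_m(R)$. Letting $m\to\infty$ and then $R\to\infty$ gives
\begin{equation}\label{terms}
\int_MV_m\cdot V'_m\,d\mu_m\to\langle V,V'\rangle_\infty,\qquad\int_MPu_m\cdot A_{u_m}(V_m,V_m)\,dv\to Q_\infty(V)-E_\infty(V).
\end{equation}
With Lemma \ref{bessel}, this yields
\begin{equation}\label{Qlsc}
\liminf_{m\to\infty}Q_{u_m}(V_m)\ge Q_\infty(V).
\end{equation}

\emph{Step 3: $\limsup_m\sigma^m_j\le\sigma_j$.} The space $\mathcal D\cap\mathcal T$ is dense in $\mathcal T$, as one sees by applying the smooth projections $\Pi(u)$ and $\Pi(\omega_i)$ to $\mathcal D$. For $\varphi\in\mathcal D\cap\mathcal T$ let $I_m\varphi=\Pi(u_m)\varphi_m\in\mathcal T_m$. By Theorem \ref{thmA}(i), $\Pi(u_m)\varphi^0\to\varphi^0$ and $\Pi(u_m\circ e^i_m)\varphi^i\to\varphi^i$ in $C_c^\infty$. Hence $\|I_m\varphi-\varphi_m\|_m\to0$. Lemma \ref{bessel} and (\ref{terms}) give
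$$Q_{u_m}(I_m\varphi)\to Q_\infty(\varphi),\qquad\|I_m\varphi\|^2_{L^2(\mu_m)}\to\langle\varphi,\varphi\rangle_\infty .$$
As $I_m$ is linear, these limits are uniform on the unit sphere of any $j$-dimensional subspace of $\mathcal D\cap\mathcal T$. The min-max principle gives the claim.

\emph{Step 4: $\liminf_m\sigma^m_j\ge\sigma_j$.} By (\ref{coercive}) and Step 3, the sequence $\sigma^m_j$ is bounded. Pass to a subsequence along which it tends to its lower limit $\sigma$. Take $L^2(\mu_m)$-orthonormal eigenfields for $\sigma^m_1,\dots,\sigma^m_j$. By (\ref{coercive}) they are bounded in $\|\cdot\|_m$, so we may assume that they have profiles. These profiles are orthonormal by (\ref{terms}). Applying (\ref{Qlsc}) to linear combinations shows that $Q_\infty(V)\le\sigma\langle V,V\rangle_\infty$ on their $j$-dimensional span. Hence $\sigma_j\le\sigma$.

This proves $\sigma^m_j\to\sigma_j$. The numbers of negative and of zero eigenvalues $\sigma^m_j$ are $\Ind(u_m)$ and $\Nul(u_m)$. Let $k$ and $k'$ be the right sides of (\ref{lsc}) and (\ref{usc}). Then $\sigma_{k'+1}>0$, and $\sigma_k<0$ if $k\ge1$. The same strict inequalities hold for $\sigma^m_{k'+1}$ and $\sigma^m_k$ when $m$ is large. This gives (\ref{lsc}) and (\ref{usc}).
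\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Take $M=\partial\Sigma$ and let $P$ be the Dirichlet-to-Neumann operator. Then $E(V)$ is the Dirichlet integral of the harmonic extension of $V$, and the $P$-harmonic maps are exactly the traces of free boundary harmonic maps. For $n=1$, $P_\Sp$ is the Dirichlet-to-Neumann operator of the unit disc. So bubbles are the traces of nonconstant free boundary harmonic discs.

Every $Y$ in (\ref{fb}) is the sum of the harmonic extension of its trace $V$ and a field $Y_0\in H^1_0(\Sigma,\R^\ell)$. The form (\ref{fb}) then equals $Q_{U|_{\partial\Sigma}}(V)+\int_\Sigma|\nabla Y_0|^2$. Hence a free boundary harmonic map and its trace have the same index and nullity. The result follows from Theorems \ref{thmA} and \ref{thmB}.
\end{proof}

\end{document}
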